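\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3cm, bottom=3cm, left=3.2cm, right=3.2cm]{geometry}

\newcommand\bC{{\mathbb C}}
\newcommand\bH{{\mathbb H}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fp{{\mathfrak p}}
\newcommand\ft{{\mathfrak t}}
\newcommand\fu{{\mathfrak u}}
\newcommand\fz{{\mathfrak z}}
\newcommand\CB{{\mathcal B}}
\newcommand\CN{{\mathcal N}}
\newcommand\CO{{\mathcal O}}
\newcommand\CP{{\mathcal P}}
\newcommand\CS{{\mathcal S}}
\newcommand\wti[1]{{\widetilde{#1}}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\conv{\operatorname{conv}}
\newcommand\triv{\mathsf{triv}}
\newcommand\sgn{\mathsf{sgn}}
\newcommand\IM{\mathsf{IM}}

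\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Springer representations and extremal unitary representations]{Springer representations, a convex Dirac inequality, and extremal unitary unramified representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two sharp bounds, uniformly in all types, for the unitary subquotients of the unramified principal series of a split $p$-adic group. First, among the exponents carried by a fixed Weyl group type in the Jacquet modules of unitary representations there is a largest one, given by the $SL(2)$ of an induced nilpotent orbit in the dual Lie algebra. Consequently, a Langlands quotient with generic tempered data and strongly regular exponent is unitary only if the exponent is half the neutral element of an even nilpotent orbit. Second, the ball in the Dirac inequality can be replaced by the convex hull of a Weyl group orbit, and the inequality also holds in the closure order of nilpotent orbits. This is a $p$-adic form of a conjecture of Salamanca-Riba and Vogan. Both bounds are attained by Aubert duals of tempered representations.
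\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a split semisimple group over a nonarchimedean local field. Choose a split maximal torus $T$ and a Borel subgroup containing it, with roots $\Phi\supset\Phi^+\supset\Pi$, Weyl group $W$, and longest element $w_0$. Put $\ft=X_*(T)\otimes\bC$ and $\ft^\vee=X^*(T)\otimes\bC$, with real forms $\ft_\bR$, $\ft^\vee_\bR$ and pairing $\langle~,~\rangle$. Then $\ft^\vee$ is a Cartan subalgebra of the Lie algebra $\fg^\vee$ of the dual group $G^\vee$, and the roots of $\fg^\vee$ are the coroots $\alpha^\vee\in\ft$. Fix a $W$-invariant inner product $(~,~)$ on $\ft^\vee_\bR$. Write $\lambda\preceq\lambda'$ if $\langle\omega,\lambda\rangle\le\langle\omega,\lambda'\rangle$ for all dominant $\omega\in\ft_\bR$. For dominant $\lambda,\lambda'$ this means that $\lambda$ lies in the convex hull $\conv(W\lambda')$.

The graded affine Hecke algebra $\bH$ is generated by $\bC[W]$ and $S(\ft)$, subject to
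\begin{equation}\label{e:rel}
s_\alpha\,\omega-s_\alpha(\omega)\,s_\alpha=\langle\omega,\alpha\rangle,\qquad \alpha\in\Pi,\ \omega\in\ft .
\end{equation}
All modules will be finite dimensional. Hermitian and unitary modules are defined by the star operation
\begin{equation}\label{e:star}
w^*=w^{-1},\qquad \omega^*=-\omega+2T_\omega,\qquad
T_\omega=\frac12\sum_{\alpha\in\Phi^+}\langle\omega,\alpha\rangle s_\alpha\qquad(\omega\in\ft_\bR).
\end{equation}
For $\nu\in\ft^\vee_\bR$, the irreducible subquotients of the unramified principal series $X(\nu)$ of $G$ correspond to the simple $\bH$-modules with central character $W\nu$ \cite{L1}. The correspondence preserves unitarity in both directions \cite{BM1,BM2}, so we work with $\bH$ throughout. The involution $\IM$, given by $s_\alpha\mapsto-s_\alpha$ and $\omega\mapsto-\omega$, preserves unitarity. The images of tempered modules under $\IM$ are called \emph{anti-tempered}.

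For $J\subset\Pi$, let $\fp_J=\fm_J+\fu_J$ be the standard parabolic subalgebra of $\fg^\vee$. Let $\fa_J\subset\ft_\bR$ and $\fa_J^\vee\subset\ft_\bR^\vee$ be the subspaces fixed by $W_J$, and $\fa_J^+$ the dominant cone in $\fa_J$. Elements of $\fa_J$ are characters of $\fp_J$. The subalgebra generated by $W_J$ and $\ft$ is $\bH_J=\bH_J^0\otimes S(\fa_J)$, and restriction to $\bH_J$ plays the role of the Jacquet functor. If $\sigma$ is an irreducible $W_J$-representation and $V$ an $\bH$-module, the joint eigenvalues of $\fa_J$ on $\Hom_{W_J}[\sigma,V]$ are the \emph{exponents of $V$ on $\sigma$}. They are the central exponents of those composition factors of $V|_{\bH_J}$ which contain $\sigma$.

A simple module with real central character is the unique simple quotient $L(J,\tau,\xi)$ of a standard module
\[
X(J,\tau,\xi)=\bH\otimes_{\bH_J}(\tau\otimes\bC_\xi),
\]
where $\tau$ is a simple tempered $\bH_J^0$-module, $\xi\in\fa_J^\vee$, and $\langle\alpha^\vee,\xi\rangle>0$ for $\alpha\in\Pi\setminus J$ \cite{Ev}. The module $\tau$ is \emph{generic} if it contains the sign representation of $W_J$.

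Ciubotaru \cite{Ci1} used the Dirac inequality to show that the outermost part of the unitary dual is governed by the three largest nilpotent orbits of $\fg^\vee$. He also observed that the inequality says nothing once $|\nu|$ is small. The question we address is: \emph{how do the remaining nilpotent orbits bound the unitary dual?}

\subsection{}
Springer's correspondence attaches to every irreducible $W$-representation a nilpotent orbit in $\fg^\vee$. We normalise it so that $\triv$ is attached to the regular orbit and $\sgn$ to the zero orbit. This differs from \cite{Ci1} by a twist with $\sgn$. For a nilpotent orbit $\CO$ of $\fg^\vee$, let $h_\CO\in\ft^\vee_\bR$ be the dominant neutral element.

Now let $\CO$ be a nilpotent orbit of $\fm_J$. The induced orbit $\Ind\CO$ is the one which meets $\CO+\fu_J$ densely \cite{LS}. Take $e$ in this intersection and a Lie triple $\{e,h,f\}$. Then $h\in\fp_J$, and we define $\xi_J(\CO)\in\fa_J^\vee$ by
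\begin{equation}\label{e:xi}
\langle\omega,\xi_J(\CO)\rangle=\tfrac12\,\omega(h),\qquad\omega\in\fa_J.
\end{equation}
This does not depend on the choices (see \S\ref{s:induced}). The main result is the following.

\begin{theorem}\label{t:main}
Let $J\subset\Pi$, and let $\sigma$ be an irreducible $W_J$-representation attached to the nilpotent orbit $\CO$ of $\fm_J$.
\begin{enumerate}
\item Every exponent $\xi$ on $\sigma$ of a unitary $\bH$-module satisfies $\operatorname{Re}\xi\preceq\xi_J(\CO)$.
\item The element $\xi_J(\CO)$ is an exponent on $\sigma$ of a simple anti-tempered, hence unitary, module with central character $h_{\Ind\CO}/2$.
\end{enumerate}
\end{theorem}

In particular, if $L(J,\tau,\xi)$ is unitary, then $\xi\preceq\xi_J(\CO)$ for every orbit $\CO$ attached to a $W_J$-type of $\tau$. When $\xi$ is large, this forces it to come from an $SL(2)$ in $G^\vee$, as it would for an Arthur parameter.

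\begin{corollary}\label{c:regular}
Suppose that $\tau$ is generic and that $\xi$ is strongly regular, meaning that $\langle\alpha^\vee,\xi\rangle\ge1$ for all $\alpha\in\Pi\setminus J$. If $L(J,\tau,\xi)$ is unitary, then $\fp_J$ is the Jacobson--Morozov parabolic subalgebra of an even nilpotent orbit $\CO$, and $\xi=h_\CO/2$.
\end{corollary}

Theorem \ref{t:main} also gives a test which uses a single weight of the module and does not require $|\nu|$ to be large. Let $\Lambda\subset\ft_\bR^\vee$ be the lattice spanned by the fundamental weights $\varpi_\alpha$ of $\Phi$.

\begin{corollary}\label{c:parity}
Let $\lambda\in\ft^\vee_\bR$ be a weight of $\ft$ on a unitary $\bH$-module. Then every dominant element of $\lambda+2\Lambda$ has length at least $|\lambda|$. In particular, if $\lambda\in\Lambda$, then
\[
|\lambda|\le\Big|\sum_{\alpha\in\Pi,\ \langle\alpha^\vee,\lambda\rangle\text{ odd}}\varpi_\alpha\Big|.
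\]
\end{corollary}

The second result concerns the Dirac inequality itself. Let $\wti W$ be the pin cover of $W$. Let $\CS$ be the spin module, or the sum of the two spin modules if the rank is odd. To each irreducible genuine $\wti W$-representation $\wti\sigma$ one attaches a nilpotent orbit $\CO=\Theta(\wti\sigma)$ \cite{CH}. The inequality of \cite{BCT} says that $|\nu|\le|h_\CO/2|$ if $\wti\sigma$ occurs in $V\otimes\CS$ for a unitary module $V$ with central character $\nu$. Let $\fg^\vee_{\ge1}(\nu)$ be the sum of the eigenspaces of $\operatorname{ad}\nu$ with eigenvalue at least $1$.

\begin{theorem}\label{t:dirac}
Let $V$ be a simple unitary $\bH$-module with central character $\nu\in\ft^\vee_\bR$. Suppose that $\wti\sigma$ occurs in $V\otimes\CS$, and put $\CO=\Theta(\wti\sigma)$. Then
\begin{equation}\label{e:convex}
\nu\in\conv(Wh_\CO/2)\qquad\text{and}\qquad\fg^\vee_{\ge1}(\nu)\subset\overline\CO .
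\end{equation}
In particular, $\nu=h_{\CO'}/2$ is possible only for $\CO'\subset\overline\CO$. For every $\wti\sigma$, the convex hull of the central characters of all such $V$ is exactly $\conv(Wh_\CO/2)$.
\end{theorem}

For $J=\emptyset$, Theorem \ref{t:main} is the classical bound by $\rho$, and Corollary \ref{c:regular} is contained in \cite{Cas,HM}. For $GL(n)$, the closest precedent is Bernstein's criterion \cite{Be} on the exponents of derivatives of a unitary representation. The spherical case of Corollary \ref{c:regular} can be read from the classifications in \cite{Ba,BC,Ci2}; see \cite{Ci3} for a recent treatment of the generic spherical dual. For split $SO(2n+1)$ and $Sp(2n)$, Atobe and M\'inguez \cite{AM} proved that unitary representations of good parity are of Arthur type. The general bound in \cite{JLLM} places $\nu$ in the fundamental parallelepiped, without reference to the $W$-types. Theorem \ref{t:dirac} is the analogue of the convex sharpening of Parthasarathy's inequality proposed for real groups in \cite{SRV}, and Corollary \ref{c:regular} is in the spirit of \cite{SR}. We have not found Theorems \ref{t:main} and \ref{t:dirac} in the literature. Their proofs use no classification of unitary modules.

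\smallskip

By (\ref{e:star}), the hermitian part of $\omega$ on a unitary module is $T_\omega$. So Theorem \ref{t:main} amounts to computing the largest eigenvalue of an element of $\bC[W]$. We do this in section \ref{s:eigen}, by applying the Hodge--Riemann relations to a family of Slodowy varieties over $\bP^1$. Theorem \ref{t:dirac} is proved independently, in section \ref{s:dirac}. There we use Vogan's deformation of signatures \cite{Vo}, but towards infinity instead of towards the tempered dual.

\section{Recollections about Springer representations}

Since $\bH$ depends only on the root system, we take $G^\vee$ simply connected. For $\omega\in\ft_\bR$ dominant and integral, $F_\omega$ is the simple $G^\vee$-module with highest weight $\omega$.

\begin{lemma}\label{l:nilp}
Let $\CO,\CO'$ be nilpotent orbits of $\fg^\vee$ and $\mu\in\ft^\vee_\bR$.
\begin{enumerate}
\item If $\CO'\subset\overline\CO$, then $h_{\CO'}\preceq h_\CO$.
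\item If $\CO$ meets $\fg^\vee_{\ge1}(\mu)$, then $|h_\CO/2|\le|\mu|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in\CO$, the integer $\langle\omega,h_\CO\rangle$ is the largest $m$ such that $e^m\neq0$ on $F_\omega$. This gives (1). In (2), take $\mu$ dominant and $e\in\fg^\vee_{\ge1}(\mu)$. The eigenvalues of $\mu$ on $F_\omega$ lie between $\langle\omega,w_0\mu\rangle$ and $\langle\omega,\mu\rangle$, and $e$ raises them by at least $1$. Hence $h_\CO\preceq\mu-w_0\mu$, and $|h_\CO|\le2|\mu|$.
\end{proof}

\subsection{}\label{s:springer}
Let $\CB=G^\vee/B^\vee$, where $B^\vee$ has Lie algebra $\fp_\emptyset$, and let $\wti\CN\to\CN$ be the Springer resolution. Fix a Lie triple $\{e,h,f\}$. Let $\CB_e$ be the Springer fibre, $d$ its dimension, and $S_e=e+\fz(f)$ the Slodowy slice. The preimage $\wti S_e\subset\wti\CN$ of $S_e$ is smooth of dimension $2d$, and it is semismall over its image. Let $t\in\bC^\times$ act on $\CB$ by $t^{-h}$ and on $S_e$ by $t^2\Ad(t^{-h})$. This fixes $e$, and the weights on $\fz(f)$ are positive.

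We compute equivariant (co)homology of a $\bC^\times$-variety $Z$ with the bundles
\begin{equation}\label{e:borel}
\big(Z\times(\bC^{N+1}\setminus0)\big)/\bC^\times\longrightarrow\bP^N,\qquad t\cdot(z,a)=(tz,t^{-1}a).
\end{equation}
A line of weight $m$ gives the line bundle $\CO_{\bP^N}(-m)$. Let $r$ be twice the hyperplane class. An integral $\omega\in\ft$ acts on $\mathbf Y(e)=H_*^{\bC^\times}(\CB_e)$ by the first Chern class of $G^\vee\times_{B^\vee}\bC_\omega$. At a fixed point $gB^\vee$ this class restricts to $\frac12\omega(\Ad(g^{-1})h)\,r$. We use the following known facts.

\begin{enumerate}
\item[(S1)] Springer fibres have no odd homology \cite{DLP}. Hence $\mathbf Y(e)$ is a graded free $\bC[r]$-module, with $\mathbf Y(e)/r\mathbf Y(e)=H_*(\CB_e)$. The group $W$ acts on $\mathbf Y(e)$ by convolution, preserving degrees and lifting the Springer action. The relation (\ref{e:rel}) holds with right hand side $r\langle\omega,\alpha\rangle$. See \cite{L2,CG,BMO}.

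\item[(S2)] The $\bH$-module $Y(e)=\mathbf Y(e)/(r-1)\mathbf Y(e)$ is a direct sum of simple anti-tempered modules with central character $h/2$, and so it is unitary. Every simple anti-tempered module with real central character is a summand of some $Y(e)$. See \cite{KL,L2,BM2}. For regular $e$ one gets the trivial module, with weight $\rho$; this fixes the signs above.

\item[(S3)] The $W$-types in $U_e=H_{2d}(\CB_e)\subset Y(e)$ are exactly those attached to $G^\vee e$. The $W$-types in $H_{2i}(\CB_e)$, $i<d$, are attached to orbits strictly larger than $G^\vee e$ in the closure order \cite{BoM}. The map $H_*(\CB_e)\to H_*(\CB)$ is $W$-equivariant.
\end{enumerate}

The equivariant intersection pairing in $\wti S_e$ is a symmetric $\bC[r]$-valued form on $\mathbf Y(e)$. It is $W$-invariant, because each simple reflection is an involution given by a correspondence equal to its transpose. It is definite on the real points of $U_e$, by semismallness (\cite{dCM}, or Theorem \ref{t:saito} below). Let $Q$ be its specialisation to $Y(e)$, with the sign chosen so that $Q$ is positive there. The form $Q$ should not be confused with the unitary structure in (S2).

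\subsection{}\label{s:induced}
Fix $J$. Let $P\subset G^\vee$ have Lie algebra $\fp_J$, and let $\CN_J$ and $\CB^J$ be the nilpotent cone and flag variety of $\fm_J$. The Springer resolution factors through
\[
p:\wti\CN\longrightarrow G^\vee\times_P(\CN_J+\fu_J),
\]
which is locally a smooth base change of the Springer resolution of $\fm_J$.

\begin{enumerate}
\item[(S4)] The action of $W_J$ in (S1) comes from the Springer action of $W_J$ on $p_*\bQ$. The isotypic component of a $W_J$-type attached to $\CO'\subset\CN_J$ is a sum of shifted intersection complexes with support $G^\vee\times_P(\overline{\CO'}+\fu_J)$ \cite{BoM}. In particular, if $e,h\in\fp_J$ and $e_J$ is the image of $e$ in $\fm_J$, then the inclusion $\CB^J_{e_J}\subset\CB_e$ induces a $W_J$-map in equivariant homology.
\end{enumerate}

Let $\CO$ be a nilpotent orbit of $\fm_J$ and put $d_\CO=\dim\CB^J_x$ for $x\in\CO$. For any nilpotent $e$, set
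\[
\CP_e=\{gP\in G^\vee/P\mid\Ad(g^{-1})e\in\overline\CO+\fu_J\}.
\]
This is a projective $\bC^\times$-variety, nonempty exactly when $e\in\overline{\Ind\CO}$.

Suppose that $e\in\Ind\CO$. By \cite{LS}, $\dim\CB_e=d_\CO$, and $\CP_e$ is a finite set permuted transitively by the centraliser of $e$. Both $\bC^\times$ and the unipotent radical of this centraliser are connected, so they act trivially on $\CP_e$. Thus $\Ad(g^{-1})h\in\fp_J$ for all $gP\in\CP_e$, and the centraliser of the triple is transitive on $\CP_e$. Since the triples attached to $\Ind\CO$ are conjugate, (\ref{e:xi}) is well defined.

\section{The convex Dirac inequality}\label{s:dirac}

\subsection{}
Fix an irreducible genuine $\wti W$-representation $\wti\sigma$ and put $\CO=\Theta(\wti\sigma)$. Recall that $\CS$ is unitary and $\CS\otimes\sgn\cong\CS$. We need three facts from \cite{BCT,CH}; see also \cite[\S\S2--3]{Ci1}.

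\begin{enumerate}
\item[(D1)] If $V$ is hermitian with real central character $\nu$, the Dirac operator $D$ on $V\otimes\CS$ is self-adjoint and commutes with $\wti W$ up to $\sgn$. On the isotypic components of $\wti\sigma$ and $\wti\sigma\otimes\sgn$, one has $D^2=|h_\CO/2|^2-|\nu|^2$.
\item[(D2)] $\wti\sigma$ occurs in $\sigma\otimes\CS$ for some $W$-type $\sigma$ attached to $\CO$.
\item[(D3)] If $\wti\sigma$ occurs in $\sigma\otimes\CS$ and $\sigma$ is attached to $\CO'$, then $\CO'\subset\overline\CO$.
\end{enumerate}

To see (D3), consider the virtual characters $\sum_i(-1)^iH_{2i}(\CB_e)^\phi$, where $\phi$ is an irreducible representation of the component group of the centraliser of $e$. By \cite[Theorem 1.3]{CH}, $\wti\sigma$ occurs in the tensor product of such a character with $\CS$ only if $e\in\CO$. By (S3), $\sigma$ is an integral combination of such characters with $\CO'\subset\overline{G^\vee e}$.

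Let $V$ be a $W$-representation with a nondegenerate invariant hermitian form, of signature $(p_\sigma,q_\sigma)$ on $\Hom_W[\sigma,V]$. Define
\[
s(V)=\sum_\sigma(p_\sigma-q_\sigma)\dim\Hom_{\wti W}[\wti\sigma,\sigma\otimes\CS].
\]
For a simple hermitian $\bH$-module, $s(V)$ is defined up to sign.

\begin{lemma}\label{l:vanish}
Let $V$ be a simple hermitian module with real central character $\nu$. If $|\nu|>|h_\CO/2|$, then $s(V)=0$.
\end{lemma}

\begin{proof}
Let $N^+$ and $N^-$ be the isotypic components of $\wti\sigma$ and $\wti\sigma\otimes\sgn$ in $V\otimes\CS$; they may coincide. Since $\CS\otimes\sgn\cong\CS$, the difference between the positive and negative indices is $s(V)\dim\wti\sigma$ on both. By (D1), $D:N^+\to N^-$ is a bijection which multiplies the form by a negative number. Hence $s(V)=-s(V)$.
\end{proof}

\subsection{}
Unlike unitarity, the condition $s(V)\neq0$ can be followed through reducibility points.

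\begin{proposition}\label{p:outward}
Let $V$ be a simple hermitian module with real central character $\nu$. If $s(V)\ne0$, then $\nu$ satisfies (\ref{e:convex}).
\end{proposition}

\begin{proof}
Write $V=L(J,\tau,\xi)$. By (S2), the central character of $\tau$ is $h_1/2$ for a Lie triple $\{e_1,h_1,f_1\}$ in $\fm_J$ with $h_1\in\ft^\vee_\bR$. Put $\nu_t=h_1/2+t\xi$. We may take $\nu=\nu_1$, and
\begin{equation}\label{e:pyth}
|\nu_t|^2=|h_1/2|^2+t^2|\xi|^2.
\end{equation}
The decomposition $\fg^\vee=[\fg^\vee,e_1]\oplus\fz(f_1)$ is stable under $\operatorname{ad}\nu$, and $[\nu,e_1]=e_1$. Let $G^\vee_{\ge0}$ be the parabolic subgroup defined by the nonnegative eigenspaces of $\operatorname{ad}\nu$. Computing the differential of the action map at $e_1$, we find that
\begin{equation}\label{e:dense}
G^\vee_{\ge0}\cdot\big(e_1+\fz(f_1)\cap\fg^\vee_{\ge1}(\nu)\big)\ \text{ is dense in }\ \fg^\vee_{\ge1}(\nu).
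\end{equation}

Suppose first that $J=\Pi$, so that $V$ is tempered. As $s(V)\neq0$, $\wti\sigma$ occurs in $V\otimes\CS\cong\IM(V)\otimes\CS$. By (S2), (S3) and (D3), we get $e_1\in\overline\CO$. Lemma \ref{l:nilp}(1) gives the first half of (\ref{e:convex}). The second half follows from (\ref{e:dense}), because $h_1$ has no positive eigenvalues on $\fz(f_1)$.

In general, we use downward induction on $|h_1|$, which takes finitely many values. Let $J\ne\Pi$, so that $\xi\neq0$. By \cite{BM3}, $V$ is hermitian if and only if some $w\in W$ satisfies $wJ=J$, $w\tau\cong\tau$ and $w\xi=-\xi$. This condition persists when $\xi$ is scaled, and it implies
\begin{equation}\label{e:flip}
\nu_{-t}\in W\nu_t .
\end{equation}
Moreover, the intertwining operator gives invariant hermitian forms on the modules $X_t=X(J,\tau,t\xi)$, $t>0$. They depend analytically on $t$, their radical is the maximal submodule, and they are nondegenerate outside a discrete set. Give $L_t=L(J,\tau,t\xi)$ the quotient form.

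We have $s(L_1)\ne0$, while $s(L_t)=0$ for large $t$ by Lemma \ref{l:vanish}. So there is $t_0\ge1$ near which $s(L_t)$ is not constant. Let $X_{t_0}=X^0\supset X^1\supset\cdots$ be the Jantzen filtration. By \cite[\S3]{Vo}, for small $\epsilon>0$,
\[
s(L_{t_0\pm\epsilon})=s(L_{t_0})+\sum_{i\ge1}(\pm1)^i\,s(X^i/X^{i+1}),
\]
and $s(X^i/X^{i+1})$ is an integral combination of the numbers $s(V')$, for the hermitian composition factors $V'$ of $X^i/X^{i+1}$. Therefore $X^1$ has a hermitian composition factor $V'=L(J',\tau',\xi')$ with $s(V')\neq0$.

By the Langlands classification, $|\xi'|<t_0|\xi|$. Since $V'$ has central character $\nu_{t_0}$, (\ref{e:pyth}) shows that the central character of $\tau'$ is longer than that of $\tau$. By induction, $\nu_{t_0}$ satisfies (\ref{e:convex}).

Now $\nu$ lies on the segment from $\nu_{-t_0}$ to $\nu_{t_0}$. By (\ref{e:flip}), both ends are in $\conv(Wh_\CO/2)$, and hence so is $\nu$. Finally, take a joint eigenvector of $h_1/2$ and $\xi$ in $\fz(f_1)\cap\fg^\vee_{\ge1}(\nu)$, with eigenvalues $a$ and $b$. Then $a\le0$ and $a+b\ge1$, so $a+t_0b\ge1$. Thus
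\[
e_1+\fz(f_1)\cap\fg^\vee_{\ge1}(\nu)\subset\fg^\vee_{\ge1}(\nu_{t_0})\subset\overline\CO,
\]
and (\ref{e:dense}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dirac}]
If $V$ is unitary, $s(V)$ is the multiplicity of $\wti\sigma$ in $V\otimes\CS$, so Proposition \ref{p:outward} applies. The second assertion holds because $\CO'$ meets $\fg^\vee_{\ge1}(h_{\CO'}/2)$. For the last one, take $e\in\CO$. By (D2) and (S3), $\wti\sigma$ occurs in $V\otimes\CS$ for some simple summand $V$ of $Y(e)$. This module is unitary with central character $h_\CO/2$.
\end{proof}

\section{The largest eigenvalue of $T_\omega$}\label{s:eigen}

\subsection{}
Fix $J$, a nilpotent orbit $\CO$ of $\fm_J$, and $\omega\in\fa_J^+$. For a $W_J$-representation $N$, let $N_{\le\CO}$ be the sum of the isotypic components attached to orbits in $\overline\CO$. Both $\omega$ and $T_\omega$ commute with $W_J$, so they preserve this subspace when they act on $N$. For a Lie triple $\{e,h,f\}$ put
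\begin{equation}\label{e:ce}
c(e)=\max\big\{\tfrac12\,\omega(\Ad(g^{-1})h)\ \big|\ gP\in\CP_e^{\bC^\times}\big\},
\end{equation}
with $c(e)=-\infty$ if $\CP_e$ is empty. This depends only on the orbit of $e$, and $c(e)=\langle\omega,\xi_J(\CO)\rangle$ for $e\in\Ind\CO$.

The positivity that we need comes from Saito's direct image theorem.

\begin{theorem}[{\cite[Th\'eor\`eme 5.3.1]{Sa}}]\label{t:saito}
Let $g:Z\to A$ be a projective morphism of complex varieties, and $\eta$ the class of a $g$-ample line bundle. Let $K$ be the perverse sheaf underlying a pure Hodge module on $Z$ with polarisation $\Psi$. Then the ${}^pH^i(g_*K)$ underlie pure Hodge modules, and $\eta^i:{}^pH^{-i}(g_*K)\to{}^pH^i(g_*K)$ is an isomorphism for $i\ge0$. In particular, $g_*K$ is the sum of its shifted perverse cohomology sheaves. The form $g_*\Psi(\,\cdot\,,\eta^i\,\cdot\,)$ polarises the kernel of $\eta^{i+1}$ in ${}^pH^{-i}(g_*K)$, up to a sign depending only on $i$.
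\end{theorem}

For a $\bC^\times$-variety $Z$, write $\widehat Z\to\bP^1$ for the bundle (\ref{e:borel}) with $N=1$. Such bundles are used in \cite{BMO} to construct shift operators. Hodge--Riemann relations for equivariant intersection forms appear, in another setting, in \cite{Wi}.

\begin{proposition}\label{p:HR}
The eigenvalues of $T_\omega$ on $(U_e)_{\le\CO}$ are at most $c(e)$.
\end{proposition}

\begin{proof}
If $\CP_e$ is empty, then $(U_e)_{\le\CO}=0$ by (S4). Assume that it is not. The number $c(e)$ is a maximum of finitely many linear functions of $\omega$. By homogeneity and continuity, we may suppose that $\omega$ is integral and that $\langle\omega,\alpha\rangle>0$ for $\alpha\in\Pi\setminus J$.

\smallskip

\emph{Step 1: a contraction.} The variety $\widehat{S_e}$ is the total space of a sum of line bundles of negative degree on $\bP^1$. Its affinisation $\widehat{S_e}\to A$ is projective, contracts the zero section to a point $o$, and is an isomorphism elsewhere.

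Let $E$ be the bundle over $\bP^1$ attached to $\wti S_e$. It is smooth of dimension $2d+1$. Let $E_J$ be the bundle attached to the preimage of $S_e$ in $G^\vee\times_P(\CN_J+\fu_J)$. We obtain projective maps
\[
E\xrightarrow{\ p\ }E_J\xrightarrow{\ g\ }A .
\]
The fibre of $gp$ over $o$ is $\widehat{\CB_e}$, of dimension $d+1$. Away from $o$, the map $gp$ is semismall onto its image.

Since $S_e$ is transverse to the adjoint orbits, $p$ is semismall and (S4) applies to it. By Theorem \ref{t:saito}, $p_*\bQ_E[2d+1]$ underlies a Hodge module, polarised up to a global sign by Poincar\'e duality. The summand
\[
K=(p_*\bQ_E[2d+1])_{\le\CO}
\]
is a sum of components in the decomposition by strict support, so it is also polarised. It is supported on the closed subvariety $Z\subset E_J$ defined by $\overline\CO+\fu_J$. The fibre of $Z$ over $o$ is $\widehat{\CP_e}$.

\smallskip

\emph{Step 2: for rational $c>c(e)$, the class $\eta=cr-\omega$ is $g$-ample on $Z$.} Embed $G^\vee/P$ in the space of lines $\bP(F_\omega)$. Then $-\omega$ is the hyperplane class, so $\eta$ is ample on the fibres over points other than $o$.

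The limit of a point of $\CP_e$ under $t^h$, as $t\to\infty$, is a fixed point of $\CP_e$. It is given by the component of highest $h$-eigenvalue. By (\ref{e:ce}), $\CP_e$ is therefore contained in $\bP(F')$, where $F'\subset F_\omega$ is the sum of the $h$-eigenspaces with eigenvalue at most $2c(e)$. An eigenvector with eigenvalue $m$ has $\bC^\times$-weight $-m$. Hence
\[
\widehat{\CP_e}\subset\bP\Big(\bigoplus_i\CO_{\bP^1}(m_i)\Big),\qquad m_i\le2c(e).
\]
On this bundle of lines, $\eta$ is the dual tautological class plus $2c$ times the class of a fibre. It is ample because $2c>m_i$ for all $i$. A class which is ample on every fibre of a proper map is relatively ample.

\smallskip

\emph{Step 3: the Hodge--Riemann relations.} By Step 1, ${}^pH^i(g_*K)$ is supported at $o$ for $i\neq0$. The costalks of a perverse sheaf lie in nonnegative degrees. So for $i<0$, the space ${}^pH^i(g_*K)$ is the degree $i$ costalk of $g_*K$ at $o$:
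\[
{}^pH^i(g_*K)=H_{2d+1-i}(\widehat{\CB_e},\bQ)_{\le\CO}.
\]
This vanishes for $i<-1$. For $i=-1$ it is the space of rational points of $(U_e)_{\le\CO}$, through the map $v\mapsto\widehat v$ which sends a component $C$ of $\CB_e$ to $\widehat C$. In particular ${}^pH^3(g_*K)=0$, and all of ${}^pH^{-1}(g_*K)$ is primitive.

This Hodge structure consists of classes of algebraic cycles, so a polarisation of it is a definite form. By Theorem \ref{t:saito}, the quadratic form
\[
v\longmapsto\int_E\eta\cdot\widehat v\cdot\widehat v=\pm2\big(c\,Q(v,v)-Q(\omega v,v)\big)
\]
is definite, with a sign independent of $c$. For the equality, integrate first along the fibres of $E\to\bP^1$, and note that $\int_{\bP^1}r=2$. Letting $c\to\infty$ determines the sign, since $Q(v,v)>0$. Letting $c\to c(e)$ then gives
\begin{equation}\label{e:half}
Q(\omega v,v)\le c(e)\,Q(v,v)\qquad\text{for all real }v\in(U_e)_{\le\CO}.
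\end{equation}

\smallskip

\emph{Step 4: symmetrisation.} Let $\delta$ be an automorphism of $G^\vee$ which acts on $\ft^\vee$ by $-w_0$. It sends $(J,\CO,\omega)$ to a triple $(J',\CO',\omega')$ of the same kind, with $\omega'=-w_0(\omega)$. An automorphism of a reductive Lie algebra which is $-1$ on a Cartan subalgebra preserves every nilpotent orbit, because a neutral element is conjugate to its negative. Applied to $\fg^\vee$, this shows that the number $c(e)$ is the same for the two triples. Applied to $\fm_J$, it shows that $\delta$ and $w_0$ induce the same bijection between the nilpotent orbits of $\fm_J$ and $\fm_{J'}$. Hence $w_0(U_e)_{\le\CO}=(U_e)_{\le\CO'}$.

The relation (\ref{e:rel}) says that $\omega\mapsto\omega-T_\omega$ is $W$-equivariant for conjugation in $\bH$. This gives $w_0\,\omega'\,w_0=-\omega+2T_\omega$. By the $W$-invariance of $Q$ and by (\ref{e:half}) for the second triple,
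\[
Q\big((-\omega+2T_\omega)v,v\big)=Q(\omega'w_0v,w_0v)\le c(e)\,Q(v,v).
\]
Adding (\ref{e:half}), we get $Q(T_\omega v,v)\le c(e)\,Q(v,v)$. The operator $T_\omega$ is symmetric for the positive definite form $Q$ on the real points of $(U_e)_{\le\CO}$, and the claim follows.
\end{proof}

\subsection{}
It remains to compare the numbers $c(e)$ for different orbits. For this we use the unitarity of the modules $Y(e)$. If $v$ is a vector in a unitary module $V$ and $\omega v=av$, then (\ref{e:star}) gives
\begin{equation}\label{e:real}
\operatorname{Re}(a)\,(v,v)_V=(T_\omega v,v)_V .
\end{equation}

\begin{theorem}\label{t:eigen}
For every $W$-representation $N$, the eigenvalues of $T_\omega$ on $N_{\le\CO}$ are at most $\langle\omega,\xi_J(\CO)\rangle$.
\end{theorem}

\begin{proof}
Let $c$ be the largest of the numbers $c(e)$. Choose $e$ with $c(e)=c$ whose orbit is maximal for this property in the closure order. Every $W$-type occurs in some $U_{e'}$. By Proposition \ref{p:HR}, it is therefore enough to show that $e\in\Ind\CO$.

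After conjugation, we have $e\in\overline\CO+\fu_J$, $h\in\fp_J$ and $\omega(h)=2c$. Let $e_J\in\overline\CO$ be the image of $e$ in $\fm_J$.

Take $x\in\CO$ and a component of $\CB^J_x$. Its class in $H_{2d_\CO}(\CB^J)$ is nonzero, and it lies in $H_{2d_\CO}(\CB^J)_{\le\CO}$ by (S3). When $x$ tends to $e_J$ along a curve in $\CO$, the component specialises to a homologous cycle in $\CB^J_{e_J}$. Hence there is a class in $H_{2d_\CO}(\CB^J_{e_J})_{\le\CO}$ with nonzero image in $H_*(\CB^J)\subset H_*(\CB)$. Lift it to a homogeneous class in $H^{\bC^\times}_*(\CB^J_{e_J})_{\le\CO}$, and push it forward to $\CB_e$. By (S4), we obtain $y\in\mathbf Y(e)_{\le\CO}$ of degree $2d_\CO$ such that
\[
y\notin r\,\mathbf Y(e),\qquad \omega y=c\,r\,y .
\]
The last equation holds because $\omega$ is pulled back from $G^\vee/P$, and $y$ is supported over the base point.

Choose a graded $W$-equivariant isomorphism $\mathbf Y(e)\cong H_*(\CB_e)\otimes\bC[r]$. Then $y=\sum_{j\ge0}r^jy_j$, with $y_j\in H_{2d_\CO+2j}(\CB_e)$ and $y_0\ne0$. The image $v=\sum_jy_j$ of $y$ in the unitary module $Y(e)$ satisfies $\omega v=cv$. By (\ref{e:real}),
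\begin{equation}\label{e:tight}
(T_\omega v,v)_{Y(e)}=c\,(v,v)_{Y(e)}.
\end{equation}

The $W$-isotypic components of $Y(e)$ are orthogonal and stable under $T_\omega$. By Proposition \ref{p:HR}, all eigenvalues of $T_\omega$ on $Y(e)_{\le\CO}$ are at most $c$. By the choice of $e$, they are strictly less than $c$ on the components attached to larger orbits. So (\ref{e:tight}) forces $v$ to have no projection to those components. By (S3), $v\in U_e$. Since $y_0\neq0$, this means that $\dim\CB_e=d_\CO$. Thus the orbit of $e$ lies in $\overline{\Ind\CO}$ and has the same dimension as $\Ind\CO$, and so $e\in\Ind\CO$.
\end{proof}

\section{Unitarity results}

\subsection{}
We can now prove the remaining statements from the introduction.

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Let $V$ be unitary, and let $v\ne0$ be a vector in its $\sigma$-isotypic component on which $\fa_J$ acts by $\xi$. Then $v\in V_{\le\CO}$. For $\omega\in\fa_J^+$, Theorem \ref{t:eigen} and (\ref{e:real}) give
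\[
\langle\omega,\operatorname{Re}\xi\rangle\le\langle\omega,\xi_J(\CO)\rangle .
\]
The same inequality follows for every dominant $\omega\in\ft_\bR$, because its average over $W_J$ lies in $\fa_J^+$.

(2) Take $e\in(\CO+\fu_J)\cap\Ind\CO$. By \S\ref{s:induced}, $h\in\fp_J$ and $\dim\CB^J_{e_J}=\dim\CB_e$. So the top homology of $\CB^J_{e_J}$ embeds in $U_e\subset Y(e)$. It contains $\sigma$, and $\fa_J$ acts on it by $\xi_J(\CO)$. Now apply (S2).
\end{proof}

\begin{example}
Let $W=S_{a+b}$ and $W_J=S_a\times S_b$, and let $\omega\in\fa_J^+$ be the fundamental coweight. If $\sigma$ corresponds to the pair of partitions $(\lambda,\mu)$, the induced orbit is $\lambda+\mu$, and $\langle\omega,\xi_J(\CO)\rangle=\frac12\sum_i\lambda_i\mu_i$. Here Theorem \ref{t:eigen} can be checked directly. On $\Hom_{W_J}[\sigma,\sigma_\kappa]$, the element $2T_\omega$ acts by the sum of the contents of the partition $\kappa$ minus those of $\lambda$ and $\mu$. This is largest for $\kappa=\lambda+\mu$, where it equals $\sum_i\lambda_i\mu_i$.
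\end{example}

Both corollaries come from the case $\CO=0$.

\begin{lemma}\label{l:sign}
Let $\mu\in\fa_J^\vee$ satisfy $\langle\alpha^\vee,\mu\rangle\ge1$ for all $\alpha\in\Pi\setminus J$. Let $\xi$ be a real exponent of a unitary module on the sign representation of $W_J$. Then $(\mu,\xi)\le|\mu|^2$. If equality holds, then $2\mu$ is the dominant neutral element of the Richardson orbit of $\fp_J$.
\end{lemma}

\begin{proof}
Let $e\in\fu_J$ be a Richardson element with neutral element $h\in\fp_J$. Conjugating by $P$, we may assume that $h\in\ft^\vee_\bR$. Since $\fu_J\subset\fg^\vee_{\ge1}(\mu)$, Theorem \ref{t:main} and Lemma \ref{l:nilp}(2) give
\[
(\mu,\xi)\le(\mu,\xi_J(0))=(\mu,h/2)\le|\mu|\,|h/2|\le|\mu|^2 .
\]
Equality throughout forces $\mu=h/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:regular}]
The restriction of $L(J,\tau,\xi)$ to $\bH_J$ contains $\tau\otimes\bC_\xi$, so $\xi$ is an exponent on $\sgn$. Equality holds in Lemma \ref{l:sign} with $\mu=\xi$. Hence $2\xi=h_\CO$ for the Richardson orbit $\CO$. The labels of a weighted Dynkin diagram are at most $2$. So those of $\CO$ are $0$ on $J$ and $2$ on $\Pi\setminus J$.
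\end{proof}

In the two extreme cases for $\tau$, we get necessary and sufficient conditions.

\begin{proposition}
Let $\xi\in\fa_J^\vee$ be strongly regular.
\begin{enumerate}
\item The spherical module with central character $\xi$ is unitary if and only if $\xi=h_\CO/2$ for an even nilpotent orbit $\CO$.
\item If $\tau$ is the Steinberg module, then $L(J,\tau,\xi)$ is unitary if and only if it is hermitian and irreducible under $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The spherical module is $L(J,\tau,\xi)$, where $\tau$ is the irreducible principal series with central character $0$. This $\tau$ is generic, so the condition is necessary. Conversely, for $e\in\CO$, the spherical module at $h_\CO/2$ is a summand of $Y(e)$.

(2) The condition is clearly sufficient. Suppose that $L(J,\tau,\xi)$ is unitary. It equals $\bC[W]v$, where $W_J$ acts on $v$ by $\sgn$ and $\fa_J$ by $\xi$. By Corollary \ref{c:regular}, $\xi=h_\CO/2$ for the Richardson orbit $\CO$. Apply section \ref{s:eigen} to the zero orbit of $\fm_J$ and to $\omega=(\xi,\cdot\,)$. For $e'$ in an orbit $\CO'\subset\overline\CO\setminus\CO$, we have $c(e')\le|\xi|\,|h_{\CO'}/2|<|\xi|^2$. By Proposition \ref{p:HR} and (\ref{e:real}), $v$ lies in the $W$-isotypic components attached to $\CO$.

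For $e\in\CO\cap\fu_J$, the set $\CP_e$ is a point, since the centraliser of $e$ lies in its Jacobson--Morozov parabolic. By (S4), $U_e$ then contains the sign representation of $W_J$ once. So $\Ind_{W_J}^W\sgn$ has just one constituent attached to $\CO$, and its quotient $\bC[W]v$ is irreducible.
\end{proof}

The unitary modules which are irreducible under $W$ are listed in \cite{BM4}.

\begin{proof}[Proof of Corollary \ref{c:parity}]
Applying $\IM$, it is equivalent to prove that $|\lambda^\flat|\ge|\lambda|$ whenever $\lambda^\flat=2\mu-\lambda$ is dominant and $\mu\in\Lambda$. Let $w$ be the shortest element of $W$ such that $w\mu$ is dominant. The positive roots $\beta$ made negative by $w$ are those with $\langle\beta^\vee,\mu\rangle\le-1$. For these,
\[
\langle\beta^\vee,\lambda\rangle=2\langle\beta^\vee,\mu\rangle-\langle\beta^\vee,\lambda^\flat\rangle\le-2 .
\]
For $\alpha\in\Pi$, the element $s_\alpha\alpha^\vee-1$ of $\bH$ sends vectors of weight $\lambda'$ to vectors of weight $s_\alpha\lambda'$, and its square is $1-(\alpha^\vee)^2$. Following a reduced expression of $w$, we find a nonzero vector $v$ of weight $w\lambda$.

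Let $J$ be the set of simple roots orthogonal to $w\mu$. For $\alpha\in J$, the root $\beta=w^{-1}\alpha$ is positive, so $\langle\alpha^\vee,w\lambda\rangle=-\langle\beta^\vee,\lambda^\flat\rangle\le0$. A principal series $\bH_J\otimes_{S(\ft)}\bC_{w\lambda}$ with antidominant parameter is generated by its sign vector \cite{Ka,BM3}. Hence its nonzero quotient $\bH_Jv$ contains $\sgn$. The projection of $w\lambda$ to $\fa_J^\vee$ is thus an exponent on $\sgn$. Lemma \ref{l:sign}, applied to $w\mu$, gives $(\mu,\lambda)\le|\mu|^2$. Finally,
\[
|\lambda^\flat|^2-|\lambda|^2=4\big(|\mu|^2-(\mu,\lambda)\big)\ge0.\qedhere
\]
\end{proof}

\subsection{}
The paper \cite{Ci1} ends with the question of unitarity at the central character $h_{\min}/2$ of the smallest orbit in the image of $\Theta$. The Dirac inequality excludes nothing there, but Corollary \ref{c:parity} does. We number the simple roots of $\fg^\vee$ as in Bourbaki.

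\begin{example}
For $F_4$, the orbit is $F_4(a_3)$ and $h_{\min}/2=\varpi_2$. Identify $\Lambda$ with the root lattice of type $D_4$, so that $\varpi_1=(1,1,0,0)$ and $\varpi_2=(2,1,1,0)$. The element $\lambda=(1,-1,2,0)$ of $W\varpi_2$ is congruent modulo $2\Lambda$ to the shorter dominant weight $\varpi_1$. So no module with the weight $\lambda$ is unitary.

This weight is even on the subsystem of type $C_3$, so it generates an irreducible principal series of dimension $48$ for the corresponding subalgebra. Among the $19$ simple modules tabulated in \cite{Ci1}, only the one labelled $7_b$ has dimension at least $48$. It is the only non-unitary module in that table, where it is detected by the signature calculations of \cite{Ci2}. At this central character, Corollary \ref{c:parity} is therefore also sufficient for unitarity.
\end{example}

\begin{example}
For $E_8$, the orbit is $E_8(a_7)$ and $h_{\min}/2=\varpi_5$, with $|\varpi_5|^2=20$ when the roots have squared length $2$. The Weyl group is transitive on the $135$ nonzero classes in $\Lambda/2\Lambda$ whose squared lengths are divisible by $4$. The weights $\varpi_1$, $\varpi_2$, $\varpi_6$ and $\varpi_2+\varpi_8$ have squared lengths $4$, $8$, $12$ and $16$. Hence each of the sets
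\[
\{1\},\qquad\{2\},\qquad\{6\},\qquad\{2,8\}
\]
is the set of odd coordinates of some weight of the principal series at $h_{\min}/2$. No subquotient with such a weight is unitary.
\end{example}

\begin{remark}
Theorems \ref{t:main} and \ref{t:dirac} are optimal bounds, but they do not classify the unitary dual. In the situation of Corollary \ref{c:regular}, one expects that the $SL(2)$ attached to $\CO$ can be chosen to commute with the Langlands parameter of $\tau$, so that the parameter of $L(J,\tau,\xi)$ is of Arthur type. This is automatic in the spherical case. We have not proved it in general.
\end{remark}

\end{document}
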